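\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\swapnumbers
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{corollary}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newcommand{\QQ}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\FF}{\mathbb F}
\newcommand{\CC}{\mathbb C}\newcommand{\PP}{\mathbb P}\newcommand{\Aff}{\mathbb A}
\newcommand{\cL}{\mathcal L}\newcommand{\cN}{\mathcal N}\newcommand{\cV}{\mathcal V}
\newcommand{\fS}{\mathfrak S}\newcommand{\fq}{\mathfrak q}
\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}
\DeclareMathOperator{\Sel}{Sel}\DeclareMathOperator{\Sha}{Sha}
\DeclareMathOperator{\Pic}{Pic}\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\SL}{SL}

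\begin{document}
\numberwithin{equation}{section}
\setcounter{tocdepth}{1}
\title[Plane quartics of rank zero and one]{Plane quartics of rank zero and of rank one are Zariski dense in moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $r=0$ and for $r=1$, we prove that the curves of genus three over $\QQ$ whose Jacobian has Mordell--Weil rank exactly $r$ are Zariski dense in the moduli space. The proof is a $2$-descent in non-isotrivial pencils, followed in rank zero by a second descent. It uses the theorem of Green, Tao and Ziegler, and assumes neither Schinzel's hypothesis nor the finiteness of Tate--Shafarevich groups.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction.}

\subsection{Jacobians of prescribed rank}
One expects the Jacobian of a typical curve over $\QQ$ to have rank $0$ or $1$, with both values occurring often. A basic test is whether the curves of each of these ranks are Zariski dense in the moduli space $\mathcal M_g$.

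For hyperelliptic curves, and hence in genus two, such questions can be approached through quadratic twists, which change the arithmetic and fix the point of moduli. Following the work of Mazur and Rubin \cite{MR} on elliptic curves, Yu \cite{Yu} found hyperelliptic twists of rank zero. Koymans and Morgan \cite{KM} found hyperelliptic twists of rank one, in every genus.

\subsection{The limitations of twisting and averaging}
A general curve of genus three is a plane quartic without automorphisms, so it has no twists. One has to move in moduli, and then the discriminant acquires new prime factors.

One can instead average over a family. Building on work of Thorne, Laga \cite{Laga} proved that the average rank of the plane quartics with a marked rational flex is at most $5/2$. A positive proportion of these curves therefore have rank $1$ or $2$, but the bound does not decide which. It says nothing about rank $0$, since the flex gives a point of infinite order.

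\subsection{The main result}
We settle the question in genus three, for both ranks.

\begin{theorem}\label{main}
Let $r\in\{0,1\}$. The smooth plane quartics $C$ over $\QQ$ whose Jacobian $J$ satisfies
$$\operatorname{rank}J(\QQ)=r,\qquad \End(J_{\overline\QQ})=\Z$$
are Zariski dense in $\mathcal M_3$. This remains true if we also require that all $28$ bitangents be rational, and that
\begin{enumerate}
\item for $r=1$, $\Sha(J)[2^\infty]=0$;
\item for $r=0$, $\Sha(J)[2^\infty]\simeq(\Z/2)^2$, with $\Pic^1_C$ a non-zero element.
\end{enumerate}
\end{theorem}

To our knowledge, no value of the rank was previously known to occur on a Zariski dense subset of $\mathcal M_g$ for any $g\ge3$. The curves we construct are sparse, and we obtain nothing about proportions.

\subsection{Descent in pencils}
Part 1 concerns pencils of abelian varieties with constant $2$-torsion whose bad fibers lie over rational points. At a parameter $x/y$, the bad primes divide the values of finitely many linear forms in $(x,y)$. The theorem of Green, Tao and Ziegler makes these values prime up to prescribed factors. Inserting auxiliary primes into those factors then removes unwanted Selmer classes one at a time (Theorem \ref{first}).

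Quadratic reciprocity determines the residue symbols in the descent from congruence conditions and from one further sign, the Jacobi symbol $\leg xy$. No congruence determines this sign. We control it by asking for prime values at two points at once, $z$ and $gz$, where $g$ lies in a deep congruence subgroup of $\SL_2(\Z)$ and reverses the symbol (Proposition \ref{primes}).

\subsection{The obstruction in rank zero}
In Part 2 we obtain such pencils from seven points on a singular plane cubic. A cuspidal cubic gives rank one. In rank zero the torsor $\Pic^1_C$ intervenes. As Bruin and Lewis \cite{BL} observed, it is very often everywhere locally trivial when the bitangents are rational, and it then contributes a Selmer class.

We keep this class and arrange that it is not divisible by $2$ in $\Sha$ (Theorem \ref{second}). For this we use a pencil in which one of the seven points is the node of a varying cubic.

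\subsection{Relation to other methods}
Removing Selmer classes by auxiliary primes is the method of Swinnerton-Dyer \cite{SD}, developed in \cite{CSS,Wittenberg} under Schinzel's hypothesis. Harpaz, Skorobogatov and Wittenberg \cite{HSW} introduced the theorem of Green, Tao and Ziegler as a substitute for that hypothesis in fibration arguments, and Harpaz \cite{Ha1} combined it with descent on tori. Prime values of linear forms have been used to determine ranks by Koymans and Pagano \cite{KP}, in \cite{KM}, and by Zywina \cite{Zywina}, who treats a non-isotrivial elliptic surface. A second descent in families of twists appears in \cite{Ha2}.

The relation between flexes and the root system $E_7$ is classical, and its use in descent is due to Thorne \cite{Thorne}. The coverings defined by bitangents are those of \cite{BL}. The transformation law \eqref{kubota} is that of the theta multiplier, or of Kubota's character \cite{Kubota}.

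\subsection{Notation}
\begin{itemize}
\item $V$ is a symplectic space over $\FF_2$, with pairing $\la\,,\ra$. For a field $F\supset\QQ$ we identify $H^1(F,V)$ with $V\otimes F^\times$, written additively.
\item For $\xi\in V\otimes F^\times$ and $v\in V$ we have $\la\xi,v\ra\in F^\times/F^{\times2}$. A homomorphism $\nu:F^\times\to\FF_2$, such as a valuation modulo $2$, gives $\nu(\xi)\in V$.
\item Places of $\QQ$, including $\infty$, are denoted by $p$. The cup product $(\,,)_p$ on $V\otimes\QQ_p^\times$ is the product of $\la\,,\ra$ and the Hilbert symbol, with values in $\FF_2$.
\item \emph{Thin} has the meaning of \cite[Ch.~9]{Serre}. A thin subset of $\PP^1(\QQ)$ has $O(N)$ points of height at most $N$ \cite[\S9.7]{Serre}.
\end{itemize}

\part{Descent in pencils}

\section{Generalities and local conditions.}

\subsection{Split pencils}
Let $t_1,\dots,t_m\in\QQ$ be distinct, and let $U=\Aff^1\smallsetminus\{t_1,\dots,t_m\}$.

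\begin{definition}
A \emph{split pencil} is a principally polarized abelian scheme $A\to U$ with the following properties.
\begin{enumerate}
\item $A[2]$ is a constant group scheme $V$, which we equip with the Weil pairing.
\item The monodromy around $t_i$ on $H_1(A_t(\CC),\Z)$ is $x\mapsto x\pm2\la x,\tilde\alpha_i\ra\tilde\alpha_i$. The images $\alpha_i\in V$ of the $\tilde\alpha_i$ are non-zero and span $V$.
\item Either $A$ extends to an abelian scheme over $\infty$ (the \emph{untwisted} case), or $v\mapsto\sum_i\la v,\alpha_i\ra\alpha_i$ is bijective (the \emph{twisted} case).
\end{enumerate}
\end{definition}

Since $\Pic U=0$, every class in $H^1(U,V)$ is uniquely of the form
$$\xi=\xi_0+\sum_i\ord_i(\xi)\otimes(t-t_i),\qquad\xi_0\in V\otimes\QQ^\times.$$
We call $\xi_0$ its constant part. Let $\delta$ denote the Kummer map. Applying the monodromy to a half of $v\in V$ gives
\begin{equation}\label{orddelta}
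\ord_i\delta(v)=\la v,\alpha_i\ra\alpha_i.
\end{equation}

Fix $v_i\in V$ with $\la v_i,\alpha_i\ra=1$. Let $\cN_i\subset H^1(U,V)$ consist of the classes with $\ord_i\xi=e_i(\xi)\alpha_i$ for some $e_i(\xi)\in\FF_2$. For $\xi\in\cN_i$ put
$$r_i(\xi)=\la\xi+e_i(\xi)\delta(v_i),\alpha_i\ra\big|_{t=t_i}\in\QQ^\times/\QQ^{\times2}.$$
The evaluation makes sense because the factor $t-t_i$ does not occur. Set
$$\cL_i=\ker r_i,\qquad\fS=\bigcap_i\cL_i.$$

\subsection{Statement of the descent theorems}

\begin{theorem}\label{first}
For a split pencil, the set of $t\in U(\QQ)$ such that $\Sel_2(A_t)\subset\{\xi(t):\xi\in\fS\}$ is not thin.
\end{theorem}

For the second theorem, let $c\in H^1(U,V)$, and let $X\to U$ be the associated $A$-torsor. A \emph{$2$-covering} of $X$ is a $V$-torsor $Y\to X$ which on geometric fibers is isomorphic to multiplication by $2$. Taking the class of the fiber of $Y$ defines maps
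$$\gamma:X_t(F)\to V\otimes F^\times,\qquad\gamma(P+a)=\gamma(P)+\delta(a).$$

Let $F_i$ be the fraction field of the henselization of $\Aff^1$ at $t_i$. Its square classes are generated by $\QQ^\times$ and $t-t_i$. Hence, if $X(F_i)\neq\emptyset$, we may fix $\gamma_i\in H^1(U,V)$ whose restriction lies in $\gamma(X(F_i))$.

\begin{theorem}\label{second}
Let $A$ be a twisted split pencil whose polarization is given, on each rational fiber, by a divisor over $\QQ$. Let $c,X,Y$ be as above, and assume:
\begin{enumerate}
\item[(a)] $\fS=\delta(V)+\FF_2c$;
\item[(b)] $X(F_i)\ne\emptyset$ for all $i$, and $X_{t_0}(\QQ)\neq\emptyset$ for some integer $t_0>\max_it_i$;
\item[(c)] $\bigcap_i(\gamma_i+\cL_i)=\emptyset$.
\end{enumerate}
Then, for a set of $t\in U(\QQ)$ which is not thin, $A_t(\QQ)$ is finite, $\Sha(A_t)[2^\infty]\simeq(\Z/2)^2$, and $X_t$ is a non-zero element of this group.
\end{theorem}

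In the rest of Part 1, statements involving $X$ refer to the setting of Theorem \ref{second}.

\subsection{Local conditions}
For $t\in U(\QQ_p)$ put
$$L_p(t)=\delta(A_t(\QQ_p)),\qquad\Gamma_p(t)=\gamma(X_t(\QQ_p)).$$
By Tate duality $L_p(t)$ is its own orthogonal complement, and for odd $p$ its dimension is $\dim V$. The set $\Gamma_p(t)$ is empty or a coset of $L_p(t)$.

Both sets are locally constant in $t$. Indeed, a given class belongs to one of them exactly when the fiber at $t$ of a certain smooth proper $U_{\QQ_p}$-scheme has a $\QQ_p$-point, and this condition is open and closed.

\begin{lemma}\label{local}
There is a finite set of places $S_0\ni2,\infty$ such that the following hold for $p\notin S_0$ and $t\in U(\QQ)$.
\begin{enumerate}
\item If all $t-t_i$ are $p$-adic units, then $L_p(t)=\Gamma_p(t)=V\otimes\Z_p^\times$.
\item If $\ord_pt=-1$, then $L_p(t)=V\otimes\Z_p^\times$ in the untwisted case, and $L_p(t)=\delta(V)$ in the twisted case.
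\item Suppose $\ord_p(t-t_i)=1$. Let $N_p$ be the group of $\eta\in V\otimes\QQ_p^\times$ with $\ord_p\eta=e_p(\eta)\alpha_i$ for some $e_p(\eta)\in\FF_2$. Define $\lambda_p:N_p\to\FF_2$ by
$$(-1)^{\lambda_p(\eta)}=\leg{\la\eta+e_p(\eta)\delta(v_i),\alpha_i\ra}{p}.$$
Then $L_p(t)=\ker\lambda_p$ and $\Gamma_p(t)=\gamma_i(t)+L_p(t)$. On $N_p$ we have
\begin{equation}\label{pairing}
(\eta,\eta')_p=e_p(\eta)\lambda_p(\eta')+e_p(\eta')\lambda_p(\eta).
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $S_0$ so that outside it the $t_i$ are integral with distinct reductions, the constant parts of the $\delta(v)$ and $\gamma_i$ are units, and $A,X,Y$ spread out. In the untwisted case we spread out $A$ over $\infty$ as well.

Statement (1) and the untwisted case of (2) follow from good reduction, with Lang's theorem supplying a point of $X_t$. In the twisted case $\ord_p\delta(v)=\sum_i\la v,\alpha_i\ra\alpha_i$. Thus $\delta(V)$ has dimension $\dim V$ and equals $L_p(t)$.

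For (3), let $R$ be the strict henselization of $\Aff^1_{\Z_p}$ at the point $(p,T-t_i)$, where $T$ is the coordinate. By Abhyankar's lemma, the maximal pro-$2$ \'etale cover of $R[1/(T-t_i)]$ is obtained by extracting $2$-power roots of $T-t_i$. The monodromy on the Tate module $T_2A$ is pro-$2$, since $A[2]$ is constant. As $t-t_i$ is a uniformizer of $\QQ_p$, inertia at $p$ has the same image as geometric inertia at $t_i$.

The inertia invariants of $T_2A_t$ therefore map onto $\alpha_i^\perp\subset V$. Any invariant vector is the value at Frobenius of an unramified cocycle, and $L_p(t)$ is the image of $H^1(\QQ_p,T_2A_t)$ because $p\ne2$. Hence $\alpha_i^\perp\otimes u\subset L_p(t)$, where $u$ is a non-square unit. The class $\delta(v_i)$ has valuation $\alpha_i$, so counting dimensions gives
\begin{equation}\label{split}
L_p(t)=(\alpha_i^\perp\otimes u)\oplus\FF_2\delta(v_i),\qquad N_p=L_p(t)\oplus\FF_2(v_i\otimes u).
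\end{equation}
Thus $L_p(t)=\ker\lambda_p$. Formula \eqref{pairing} follows because $L_p(t)$ is isotropic and $(\eta,v_i\otimes u)_p=e_p(\eta)$.

Finally, the twist of $Y$ by $\gamma_i$ has an $F_i$-point. It therefore has a point over a punctured \'etale neighborhood of $t_i$ with trivial residue extension. After enlarging $S_0$, Hensel's lemma lifts $t$ to a $\QQ_p$-point of that neighborhood. Hence $\gamma_i(t)\in\Gamma_p(t)$.
\end{proof}

In case (3), if $\xi\in\cN_i$ has constant part prime to $p$, then $(-1)^{\lambda_p(\xi(t))}=\leg{r_i(\xi)}p$. A rational number which is a square modulo almost all primes is a square, so we obtain:

\begin{corollary}\label{test}
A class $\xi\in H^1(U,V)$ lies in $\cL_i$ if and only if $\xi(t)\in L_p(t)$ for all large $p$ and all $t$ with $\ord_p(t-t_i)=1$. In particular $\delta(V)\subset\fS$.
\end{corollary}

\section{The first descent.}

\subsection{Prime values with a prescribed Jacobi symbol}
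Translate $t$ by an integer so that all $t_i<0$. In the setting of Theorem \ref{second}, do this so that $t_0=0$. Write $t_i=-b_i/a_i$ with $a_i,b_i$ coprime and positive, and put $\ell_i=a_ix+b_iy$. Enlarge $S_0$ to contain the primes up to $2m+2$ and the prime divisors of the $a_i$ and of the $a_ib_j-a_jb_i$, $i\neq j$. The letter $S$ will denote a finite set of places containing $S_0$.

A pair $z=(x,y)$ of coprime positive integers is \emph{$S$-admissible} if $y\equiv1\pmod4$ and $y$ is prime to $S$. We use $z$ in place of $t=x/y$ in our notation. Write $\ell_i(z)=\kappa_in_i(z)$, where $n_i(z)$ is the part prime to $S$. The numbers $y,n_1(z),\dots,n_m(z)$ are pairwise coprime. If they are all prime we call $z$ an \emph{$S$-prime point}, and write $q_i=n_i(z)$.

We use the theorem of Green, Tao and Ziegler \cite{GT1,GT2,GTZ} in the following form. Let $\psi_1,\dots,\psi_k:\Z^2\to\Z$ be affine maps whose linear parts have non-negative coefficients and are pairwise independent. Suppose that no prime divides all values of $\prod_j\psi_j$. Then the $\psi_j$ are simultaneously prime at $\gg N^2/(\log N)^k$ points of $[1,N]^2$, for large $N$.

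\begin{proposition}\label{primes}
Let $z_0=(x_0,y_0)\in\Z_{\ge0}^2$, with $y_0\equiv1\pmod4$ prime to $S$. Let $M$ be a product of powers of primes in $S$, and let $\epsilon=\pm1$. The $S$-prime points $z\equiv z_0\pmod M$ with $\leg xy=\epsilon$ form a set which is not thin.
\end{proposition}

\begin{proof}
Let $\kappa_i$ be the $S$-part of $\ell_i(z_0)$. We may assume that $M>\max_i a_i$, and that $4p\kappa_i\mid M$ for all $i$ and all primes $p\in S$.

Choose a prime $d\equiv1\pmod{M^2}$ and a positive multiple $h$ of $M$ with $\leg hd=-1$. Choose $a>1$ with $ad\equiv1\pmod{Mh}$, and put $b=(ad-1)/h$. Then
$$g=\begin{pmatrix}a&b\\h&d\end{pmatrix}\in\SL_2(\Z)$$
has positive entries and is congruent to $1$ modulo $M$.

Let $z$ be $S$-admissible with $\gcd(y,h)=1$, and put $(x',y')=gz$. This point is $S$-admissible, with $hx'=ay'-y$ and $y'=hx+dy$. Since $4\mid h$ and $y\equiv y'\equiv1\pmod 4$, reciprocity gives
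\begin{equation}\label{kubota}
\leg{x'}{y'}=\leg h{y'}\leg y{y'}=\leg h{dy}\leg{hx}y=\leg hd\leg xy=-\leg xy.
\end{equation}

Put $z=z_0+Mn$, and consider the $2m+2$ affine functions of $n\in\Z^2$
$$y(z),\qquad \ell_i(z)/\kappa_i,\qquad y(gz),\qquad \ell_i(gz)/\kappa_i.$$
The forms $y,\ell_i,y\circ g,\ell_i\circ g$ are primitive. Their $x$-coefficients are less than $M$ for the first two kinds and at least $M$ for the last two, so the forms are pairwise independent. The values of our functions are prime to $S$. Modulo $p\notin S$ each function vanishes on a line, and $2m+2<p$ lines do not cover $\FF_p^2$.

We obtain $\gg N^2/(\log N)^{2m+2}$ points $n\in[1,N]^2$ at which all these functions are prime. Discard the $O(N\log N)$ points with $y\mid hx$. For the others, both $z$ and $gz$ are $S$-prime and congruent to $z_0$. By \eqref{kubota}, one of the two has symbol $\epsilon$. This gives more points of height $O(N)$ than a thin set contains.
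\end{proof}

\subsection{Comparison of two fibers}
Let $\cV_S$ be the tensor product of $V$ with the multiplicative group generated by the $S$-units and the forms $y,\ell_1,\dots,\ell_m$. At an $S$-prime point $z$, evaluation identifies $\cV_S$ with the classes unramified outside $S\cup\{y,q_1,\dots,q_m\}$. By Lemma \ref{local}, the group $\Sel_2(A_z)$ corresponds to a subgroup $\Sel_S(z)\subset\cV_S$.

Since $t-t_i=\ell_i/(a_iy)$, each $\xi\in\cV_S$ is uniquely $\xi^0+\mu\otimes y$, with $\xi^0\in H^1(U,V)$ and $\mu\in V$. If $\xi^0\in\cN_i$, put
$$\rho_i(\xi)=r_i(\xi^0)\,y^{\la\mu,\alpha_i\ra}.$$
For a prime $p\notin S$ dividing $\ell_i(z)$ exactly once, $\xi(z)\in N_p$ if and only if $\xi^0\in\cN_i$. In that case
\begin{equation}\label{symbol}
(-1)^{\lambda_p(\xi(z))}=\leg{\rho_i(\xi)(z)}p.
\end{equation}
The $\alpha_i$ span $V$. Hence, if all $\rho_i(\xi)$ are defined and trivial, then $\mu=0$ and $\xi\in\fS$.

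\begin{lemma}\label{close}
Let $z$ be $S$-prime. There is a product $M$ of powers of primes in $S$ such that every $S$-admissible $z'\equiv z\pmod M$ with $\leg{x'}{y'}=\leg xy$ has the following properties.
\begin{enumerate}
\item For $p\in S$, we have $L_p(z')=L_p(z)$ and $\Gamma_p(z')=\Gamma_p(z)$. Moreover $\xi(z')=\xi(z)$ in $V\otimes\QQ_p^\times$ for all $\xi\in\cV_S$.
\item For every $S$-unit $k$, every $\varepsilon\in\{0,1\}$ and every $j$,
$$\leg{ky'^{\,\varepsilon}}{n_j(z')}=\leg{ky^\varepsilon}{n_j(z)}.$$
\end{enumerate}
\end{lemma}

\begin{proof}
The first statement is local constancy. At $\infty$, both points lie in the interval $(0,\infty)\subset U(\mathbb R)$.

For sufficiently divisible $M$, the $\kappa_j$ are the same for $z$ and $z'$. Moreover $n_j(z')\equiv n_j(z)$ and $y'\equiv y$ modulo $8$ and modulo every prime of $S$. This settles the symbols $\leg k{n_j}$. For the remaining symbol, use
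$$\leg y{n_j(z)}=\leg{n_j(z)}y=\leg{\kappa_ja_j}y\leg xy.\qedhere$$
\end{proof}

\begin{proposition}\label{step}
Let $z$ be $S$-prime, and fix an index $i$. Let $\rho=ky^\varepsilon$, with $k$ an $S$-unit, be non-trivial modulo squares. There are a prime $w\notin S$ and a set of $(S\cup\{w\})$-prime points $z'$, not thin, which satisfy the conclusions of Lemma \ref{close} and
$$\ell_i(z')=\kappa_iwq_i',\qquad\ell_j(z')=\kappa_jq_j'\ \ (j\ne i),\qquad\leg{\rho(z')}w=-1.$$
For such $z'$ and $\xi\in\cV_S$, we have $\xi\in\Sel_S(z)$ if and only if $\eta=\xi(z')$ satisfies
\begin{equation}\label{relaxed}
\eta\in L_p(z')\ \ (p\ne w,q_i'),\qquad\eta\in N_p\ \ (p=w,q_i'),\qquad\lambda_w(\eta)=\lambda_{q_i'}(\eta).
\end{equation}
In the twisted case, for any $\eta\in H^1(\QQ,V)$, the condition at $p=y'$ in \eqref{relaxed} follows from the others.
\end{proposition}

\begin{proof}
Choose $w\notin S$ and $y_w\in\Z_w^\times$ such that $ky_w^\varepsilon$ is a non-residue modulo $w$. Choose $x_w\in\Z_w$ with $\ord_w\ell_i(x_w,y_w)=1$. Apply Proposition \ref{primes} to $S\cup\{w\}$, with symbol $\leg xy$ and the congruences $z'\equiv z\pmod M$ and $z'\equiv(x_w,y_w)\pmod{w^2}$. This produces the points $z'$.

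We prove the last assertion next. Pair $\eta$ with $\delta(v)$, where $v\in V$. By \eqref{orddelta} and \eqref{pairing}, the local terms at $w$ and $q_i'$ are equal. All other terms vanish, except possibly the one at $y'$. By reciprocity $\eta$ is orthogonal to $\delta(V)=L_{y'}(z')$ at $y'$, and hence lies in it. In the same way, the Selmer condition for $z$ at $y$ follows from those at the other places.

For $\xi\in\cV_S$ with $\xi^0\in\cN_j$, Lemma \ref{close} and \eqref{symbol} give
\begin{equation}\label{compare}
\lambda_{q_j}(\xi(z))=\begin{cases}\lambda_{q_j'}(\xi(z')),&j\ne i,\\ \lambda_w(\xi(z'))+\lambda_{q_i'}(\xi(z')),&j=i.\end{cases}
\end{equation}
So the Selmer conditions for $\xi(z)$ match the conditions \eqref{relaxed}, apart from those at $y$ and $y'$. In the twisted case these two are redundant. In the untwisted case both say that the coefficient of $y$, in the basis $y,\ell_1,\dots,\ell_m$, vanishes.
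\end{proof}

A class unramified outside $S\cup\{w,y',q_1',\dots,q_m'\}$ comes from $\cV_S$ exactly when its valuations at $w$ and $q_i'$ agree. Consequently
\begin{equation}\label{kernel}
\{\eta\in\Sel_2(A_{z'}):e_w(\eta)=e_{q_i'}(\eta)\}\simeq\{\xi\in\Sel_S(z):\lambda_w(\xi(z'))=0\}.
\end{equation}

\subsection{Proof of Theorem \ref{first}}\label{prooffirst}
Let $z$ be $S$-prime, and suppose that some $\xi\in\Sel_S(z)$ does not lie in $\fS$. Choose $i$ with $\rho_i(\xi)\ne1$, and apply Proposition \ref{step} with $\rho=\rho_i(\xi)$. The class $\xi(z')$ satisfies \eqref{relaxed}, with $\lambda_w=\lambda_{q_i'}=1$. For any $\eta\in\Sel_2(A_{z'})$, reciprocity and \eqref{pairing} give
$$0=\sum_p(\eta,\xi(z'))_p=e_w(\eta)+e_{q_i'}(\eta).$$
By \eqref{kernel}, $\dim\Sel_2(A_{z'})=\dim\Sel_2(A_z)-1$.

Starting from any $S_0$-prime point, we therefore reach, in finitely many steps, a set $S$ and an $S$-prime point $z$ with $\Sel_S(z)\subset\fS$. If $z'$ is $S$-prime and as in Lemma \ref{close}, the comparison in Proposition \ref{step}, with no auxiliary prime, shows that $\Sel_S(z')=\Sel_S(z)$. By Proposition \ref{primes}, these points form a set which is not thin.\qed

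\section{The second descent.}

\subsection{Preliminaries}
We need two properties of the Cassels--Tate pairing \cite[\S I.6]{Milne}, \cite{PS}. An element of $\Sha$ lies in $2\Sha$ if and only if it is orthogonal to $\Sha[2]$. If the polarization comes from a rational divisor, the pairing is alternating.

The $2$-coverings of $X_t$ are the twists of $Y_t$ by $H^1(\QQ,V)$, and their classes are the halves of $[X_t]$ in $H^1(\QQ,A_t)$. Hence
\begin{equation}\label{divisible}
[X_t]\in2\Sha(A_t)\iff\text{some class in $H^1(\QQ,V)$ lies in $\Gamma_p(t)$ for all $p$.}
\end{equation}

We also need the quadratic form of Poonen and Rains \cite[\S4]{PR}. Pull back the Poincar\'e bundle by the graph of the polarization. The theta group of this symmetric line bundle is a central extension of $V$ by $\mathbb G_m$ over $U$. For $t\in U(F)$, its connecting map $H^1(F,V)\to\operatorname{Br}F$ is a quadratic form refining the cup product, and it vanishes on $\delta(A_t(F))$. Write $\fq_p$ for its local invariant at $p$. Then $\sum_p\fq_p(\eta)=0$ for every global class $\eta$.

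\begin{lemma}\label{quadratic}
After enlarging $S_0$, there are constants $o_i\in\FF_2$ such that, in case (3) of Lemma \ref{local},
$$\fq_p(\eta)=(e_p(\eta)+o_i)\,\lambda_p(\eta)\qquad(\eta\in N_p).$$
\end{lemma}

\begin{proof}
Since $\Pic U=0$, the element $v_i$ lifts to a section of the theta group over $U$. The square of this section is a unit $\varphi_i$ on $U$. Using this lift to compute the connecting map on $v_i\otimes u$ gives the standard cocycle of the quaternion algebra $(u,\varphi_i(t))$.

For $p$ outside a finite set, its invariant is the parity $o_i$ of the order of $\varphi_i$ at $t_i$. The formula now follows from \eqref{split} and \eqref{pairing}, since $\fq_p$ vanishes on $L_p(t)$.
\end{proof}

\subsection{Proof of Theorem \ref{second}}
Begin the process of \S\ref{prooffirst} at an $S_0$-prime point close enough to $(0,1)$ that $\Gamma_p\neq\emptyset$ for $p\in S_0$. This is possible by (b), and the property persists at each step. At every point obtained, Lemma \ref{local} shows that $\Gamma_p\ne\emptyset$ for all $p\ne y$. Thus $c$ satisfies the Selmer conditions away from $y$, and hence also at $y$. So the fiber of $X$ lies in $\Sha$.

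We arrive at an $S$-prime point $z$ with $\Sel_S(z)\subset\fS$. By (a), $[X_z]$ generates $\Sha(A_z)[2]$. The Cassels--Tate pairing is alternating, so $[X_z]\in2\Sha(A_z)$. By \eqref{divisible} and Lemma \ref{local}(1), there is $\xi\in\cV_S$ with $\xi(z)\in\Gamma_p(z)$ for all $p$.

All $\rho_j(\xi+\gamma_j)$ are then defined. If they were all trivial, $\xi$ would lie in $H^1(U,V)$ and contradict (c). Choose $i$ with $\rho=\rho_i(\xi+\gamma_i)\neq1$, and let $z'$ be any of the points given by Proposition \ref{step}. As before, $[X_{z'}]\in\Sha(A_{z'})$.

We claim that $[X_{z'}]\notin2\Sha(A_{z'})$. Otherwise, let $\xi'$ be a global class lying in every $\Gamma_p(z')$, and put $\eta=\xi'+\xi(z')$. By Lemma \ref{close}, and by \eqref{compare} applied to $\xi+\gamma_j$, we have $\xi(z')\in\Gamma_p(z')$ for all $p\ne w,q_i',y'$. Hence $\eta\in L_p(z')$ at those places. At $w$ and $q_i'$ the class $\eta$ is congruent to $(\xi+\gamma_i)(z')$ modulo $L_p(z')$, so
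\begin{equation}\label{both}
\lambda_w(\eta)=\lambda_{q_i'}(\eta)=1.
\end{equation}
By the last assertion of Proposition \ref{step}, $\eta$ satisfies all of \eqref{relaxed}. Lemma \ref{quadratic} now gives
$$0=\sum_p\fq_p(\eta)=(e_w(\eta)+o_i)+(e_{q_i'}(\eta)+o_i).$$
Thus $\eta=\zeta(z')$ for some $\zeta\in\cV_S$. By Proposition \ref{step}, $\zeta\in\Sel_S(z)\subset\fS$. But then $\lambda_w(\eta)=0$ by \eqref{symbol}, contradicting \eqref{both}. This proves the claim.

By \eqref{kernel} and (a), the space $\Sel_2(A_{z'})/\delta(V)$ has dimension at most $2$. By the claim, the Cassels--Tate pairing induces a non-zero alternating form on it. So the dimension is $2$ and the form is non-degenerate.

The image of $A_{z'}(\QQ)$ lies in the kernel of the form. Hence $A_{z'}(\QQ)/2A_{z'}(\QQ)$ is generated by $V$, and the rank is zero. It follows that $\Sha[2]\simeq(\Z/2)^2$ and $\Sha[2]\cap2\Sha=0$, whence $\Sha[2^\infty]=\Sha[2]$.\qed

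\part{Plane quartics}

\section{Seven points, and the case of rank one.}

\subsection{Del Pezzo surfaces of degree two}
We recall some classical facts \cite[Chs.~VII, IX]{DO}. Seven distinct points of $\PP^2$ are in general position if no three lie on a line and no six on a conic. Their blow-up is then a double cover of the plane, by the anticanonical map, branched along a smooth quartic $C$. Every smooth complex quartic arises in this way.

Let $H,E_1,\dots,E_7$ be the usual basis of the Picard group, and let $K$ be the canonical class. The lattice $K^\perp$ is of type $E_7$. Up to sign, its $63$ roots are
$$E_i-E_j,\qquad H-E_i-E_j-E_k,\qquad 2H-\sum_{j\ne i}E_j.$$
Let $V$ be the quotient of $K^\perp\otimes\FF_2$ by its radical. It has dimension $6$, and the roots have non-zero images in it.

Each exceptional curve $E$ maps isomorphically onto a bitangent, whose contact divisor $\theta_E$ is an odd theta characteristic. The rule $E-E'\mapsto\theta_E-\theta_{E'}$ identifies $V$ with $J[2]$, compatibly with the pairings. Thus seven sections of $\PP^2$ in general position give a family of quartics with $J[2]=V$ constant and with rational bitangents. The rational theta characteristics provide rational theta divisors.

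\begin{lemma}\label{node}
Consider a smooth family of surfaces over a complex disc, obtained from $\PP^2$ by successively blowing up seven sections, which are in general position away from $0$. Suppose that on the central fiber $-K$ is nef and there is exactly one $(-2)$-curve, of class $\alpha$. Suppose that this curve does not lift to first order.

Then the central branch quartic has one node and no other singularity. The monodromy on $H_1(C,\Z)$ is the square of the transvection along a vanishing cycle, whose class in $V$ is $\alpha$.
\end{lemma}

\begin{proof}
The anticanonical models form a family of double planes, whose central member has a single singular point, of type $A_1$. Near that point the family is $w^2=xy-\tau^n$, where $\tau$ is the coordinate on the disc. The monodromy of the branch curve is the $n$-th power of a Dehn twist.

Our family is a small resolution of this threefold. Such a resolution exists only for even $n$, and it is then the pull-back by $\tau\mapsto\tau^{n/2}$ of one for $n=2$ \cite{Reid}. If $n>2$, the $(-2)$-curve therefore lifts modulo $\tau^2$. Hence $n=2$.

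Now consider a general smoothing of the nodal quartic. Its monodromy acts on $K^\perp$ by the reflection in $\alpha$, and so on $V$ by the transvection along $\alpha$. On $J[2]$ it acts by the transvection along the vanishing cycle. The two vectors therefore agree in $V$.
\end{proof}

We will use two families over $\Aff^7$. In each, general position fails exactly on a union of irreducible hypersurfaces $g_\alpha=0$, indexed by certain roots. Lemma \ref{node} will apply, with root $\alpha$, to any disc crossing $g_\alpha=0$ transversally away from the other hypersurfaces. As in \eqref{orddelta}, it follows that
\begin{equation}\label{delta}
\delta(v)=\delta_0(v)+\sum_\alpha\la v,\alpha\ra\,\alpha\otimes g_\alpha,\qquad\delta_0(v)\in V\otimes\QQ^\times.
\end{equation}

\subsection{Specialization}\label{special}
We record two consequences of Hilbert's irreducibility theorem.

First, let $k$ be a rational function field over $\QQ$, and let $G\subset k^\times$ be finitely generated. Outside a thin set of rational points, specialization is defined on $G$ and takes non-squares to non-squares. For each discrete valuation $\nu$ of $k$, there is then a homomorphism $\QQ^\times\to\FF_2$ which agrees with $\nu$ modulo $2$ on the specialized elements of $G$. We denote it again by $\nu$.

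Second, suppose that a family of quartics over a rational base dominates $\mathcal M_3$. Its $2$-adic monodromy contains an open subgroup of $\operatorname{Sp}_6(\Z_2)$. Outside a thin set of rational points, the Galois image of the fiber equals that of the family \cite[\S10.6]{Serre}, and this forces $\End(J_{\overline\QQ})=\Z$. We always choose our pencils through such a point. The same theorem, applied to the pencil, then shows that its fibers have $\End(J_{\overline\QQ})=\Z$ outside a thin set.

\subsection{Points on a cuspidal cubic}\label{cusp}
For $\tau\in\Aff^7$, take the points $(1:\tau_i:\tau_i^3)$. Restricted to this cubic, the equation of a line has no term of degree $2$, and that of a conic has no term of degree $5$. So three of the points are collinear, or six lie on a conic, exactly when their parameters have sum zero. For a root $\alpha=dH-\sum m_iE_i$ we may therefore take $g_\alpha=\sum m_i\tau_i$. All $63$ roots occur, and $g_\alpha$ is additive in $\alpha$.

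We check the hypotheses of Lemma \ref{node}. Two colliding points cross transversally, and become infinitely near along the cubic. On the central fiber, the strict transform of the cubic is an irreducible anticanonical curve of square $2$. Hence $-K$ is nef and every $(-2)$-curve is disjoint from this curve. The class $\beta$ of a $(-2)$-curve thus satisfies $g_\beta=0$. So the only $(-2)$-curve is the evident line, conic or exceptional curve, of class $\pm\alpha$. A first-order lift would make the corresponding incidence hold to first order, and $g_\alpha$ would have a double zero on the disc.

The anticanonical curve just used has a cusp, so it is the preimage of the tangent line at a rational flex $P$ of $C$. Conversely, the preimage of the tangent at an ordinary flex is an irreducible cuspidal curve, which becomes a plane cubic when $E_1,\dots,E_7$ are contracted. Hence our family dominates the irreducible moduli space of quartics with a marked flex, and in particular $\mathcal M_3$.

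On the space of smooth quartics with a marked flex, the section $4P-K_C$ of the Jacobian vanishes exactly at the hyperflexes. In characteristic zero, a torsion section over a connected base which vanishes somewhere vanishes everywhere. Thus $4P-K_C$ has infinite order on the generic member of our family.

\subsection{Proof of Theorem \ref{main} for $r=1$}
Restrict the family to a line $\tau=a+tb$, with $a,b\in\QQ^7$ general. It crosses the $63$ hyperplanes at distinct rational points. Scaling $\tau$ is a projective transformation, so the family extends smoothly over $t=\infty$. We obtain an untwisted split pencil.

Let $T=\{\alpha,\beta,\alpha+\beta\}$ run through the subsystems of type $A_2$, with roots taken up to sign. Put
$$\Delta_T=g_\alpha(a)g_\beta(b)-g_\beta(a)g_\alpha(b).$$
These are irreducible, pairwise non-proportional polynomials in $(a,b)$. Choose $(a,b)$ as in \S\ref{special}, with $G$ generated by the $\Delta_T$, the $g_\alpha(b)$, $-1$ and the constants in $\delta_0$. By N\'eron's specialization theorem \cite[\S11.1]{Serre}, we may also assume that $4P-K_C$ has infinite order at $t=0$. It then has infinite order outside a thin set of $t$.

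We claim that $\dim\fS\le7$. Write $\xi\in\fS$ as $\xi_0+\sum_\alpha e_\alpha\,\alpha\otimes g_\alpha$, with $\xi_0\in V\otimes\QQ^\times$, and put $e(T)=\sum_{\alpha\in T}e_\alpha$.

The roots pairing non-trivially with $\alpha$ come in pairs $\beta,\beta'$, one pair for each $T\ni\alpha$. At the zero of $g_\alpha$, both $g_\beta$ and $g_{\beta'}$ equal $\pm\Delta_T/g_\alpha(b)$. By \eqref{delta}, their total exponent in $r_\alpha(\xi)$ is
$$e_\beta+e_{\beta'}+e_\alpha\la v_\alpha,\beta+\beta'\ra=e(T).$$
Let $\nu$ be the valuation at $\Delta_T$. Applying it to $r_\alpha(\xi)=1$ gives $\la\nu(\xi_0),\alpha\ra=e(T)$ for each $\alpha\in T$. Summing over the three roots gives $e(T)=0$.

Every non-simple positive root is the sum of two positive roots. Hence the $e_\alpha$ are determined by their values on the seven simple roots. If they all vanish, then $\la\xi_0,\alpha\ra=r_\alpha(\xi)=1$ for all $\alpha$, and $\xi=0$. This proves the claim.

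By Theorem \ref{first}, infinitely many fibers have $\dim\Sel_2(J)\le7$, a point of infinite order, and $\End(J_{\overline\QQ})=\Z$. Since $\dim J(\QQ)[2]=6$, they have rank one and $\Sha[2]=0$. The admissible pairs $(a,b)$ are Zariski dense, so these fibers are Zariski dense in $\mathcal M_3$.\qed

\section{The case of rank zero.}

\subsection{A pencil of nodal cubics}
In affine coordinates $(1:\omega:\zeta)$, consider the cubic $\zeta(\omega^2-t)=1$. It is singular at $P_7=(0:0:1)$, and its branches there correspond to $\omega=\pm\sqrt t$. For $(u_1,\dots,u_6,t)\in\Aff^7$, let
$$P_i=\big(u_i^2-t:u_i(u_i^2-t):1\big)$$
be its point with parameter $\omega=u_i$. Write $\sigma_k$ for the elementary symmetric functions, and let $I$ run through the $3$-element subsets of $\{1,\dots,6\}$. Put
$$f(\omega)=\prod_{i=1}^6(\omega-u_i),\qquad R(t)=\sigma_1t^2+\sigma_3t+\sigma_5.$$
Modulo $\omega^2-t$, the coefficient of $\omega$ in $f$ is $-R(t)$.

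By B\'ezout's theorem, a line through $P_7$ contains at most one other point of the cubic, and a conic through $P_7$ at most four. A line $\zeta=a+b\omega$ meets the cubic where $(a+b\omega)(\omega^2-t)=1$. Hence the points indexed by $I$ are collinear exactly when $\sigma_2(u_I)=-t$. Similarly, $P_1,\dots,P_6$ lie on a conic exactly when $f$ is constant modulo $\omega^2-t$. The roots and polynomials of \eqref{delta} are therefore:
$$\begin{array}{|c|c|c|c|}\hline
E_i-E_j&\alpha_i=E_7-E_i&\alpha_I=H-\sum_{i\in I}E_i&\alpha_0=2H-\sum_{i\le6}E_i\\\hline
u_i-u_j&t-u_i^2&t+\sigma_2(u_I)&R(t)\\\hline
\end{array}$$
The polynomial $R$ is irreducible, since it has degree one in $u_6$ with coprime coefficients.

Let $E$ be the strict transform of the cubic. Away from $t=u_i^2$, the hypotheses of Lemma \ref{node} are checked as in \S\ref{cusp}, using the anticanonical divisor $E+E_7$, whose components are $(-1)$-curves.

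At $t=u_i^2$, the point $P_i$ crosses $P_7$ transversally along one branch of the cubic. The anticanonical divisor becomes a triangle, consisting of two $(-1)$-curves and the $(-2)$-curve $E_7-E_i$, so $-K$ is nef. Any other $(-2)$-curve would be disjoint from the triangle. It would then involve only the remaining five points, which are in general position. So the lemma applies here too.

For seven general points there is a cubic through them with a node at the last, and all nodal cubics are projectively equivalent over $\CC$. Hence the family dominates $\mathcal M_3$.

Intersection numbers show that $\alpha_1,\dots,\alpha_6$ form a basis of $V$, and that in $V$
\begin{equation}\label{basis}
\la\alpha_i,\alpha_j\ra=1\ \ (i\ne j),\qquad\alpha_I=\sum_{j\notin I}\alpha_j,\qquad\alpha_0=\sum_{j=1}^6\alpha_j.
\end{equation}

We fix $u$ and let $t$ vary. The bad points are
$$t_i=u_i^2,\qquad t_I=-\sigma_2(u_I),\qquad\text{and the roots $t_\pm$ of $R$.}$$
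We index these $28$ points by $b$, with $\alpha_\pm=\alpha_0$. The field $k=\QQ(u,t_+)$ is quadratic over $\QQ(u)$. It equals the rational function field $\QQ(u_1,\dots,u_5,t_+)$, so there are many specializations with all $t_b$ rational, distinct and non-zero.

A given index lies in $10$ of the sets $I^c$, and a given pair of indices in $4$. Hence \eqref{basis} gives
$$\sum_b\la v,\alpha_b\ra\alpha_b=\sum_{i=1}^6\la v,\alpha_i\ra\alpha_i.$$
This is a bijective function of $v$, so each such specialization is a twisted split pencil.

\subsection{The choice of parameters}\label{choice}
Put
$$\Pi_i=\prod_{j\ne i}(u_i+u_j),\qquad\Pi_I=\prod_{\{i,j\}\subset I}(u_i+u_j),\qquad D_I=\sigma_2(u_{I^c})-\sigma_2(u_I).$$
One has
\begin{equation}\label{cubic}
\prod_{i\in I}(\omega-u_i)\equiv\Pi_I\pmod{\omega^2-t_I}.
\end{equation}
The pairs of bad points with $\la\alpha_b,\alpha_{b'}\ra=1$ are exactly those that enter the following identities:
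\begin{equation}\label{table}
\begin{aligned}
t_i-t_j&=(u_i-u_j)(u_i+u_j),&t_i-t_{ijk}&=(u_i+u_j)(u_i+u_k),\\
t_{ijk}-t_{ijl}&=(u_i+u_j)(u_l-u_k),&t_I-t_{I^c}&=D_I,\\
R(t_i)&=\Pi_i,&R(t_I)&=-\Pi_ID_I.
\end{aligned}
\end{equation}
The last two follow from $f(-u_i)-f(u_i)=2u_iR(t_i)$ and from \eqref{cubic}.

The discriminant of $R$ is a non-zero symmetric polynomial of degree $6$. It is not divisible by $u_i\pm u_j$ or by the irreducible quadric $D_I$, since the orbits of these under permutations have total degrees $15$ and $20$. These primes are therefore unramified in $k$. Moreover $\sigma_1$ is a unit at them, so $t_\pm$ are integral there.

Modulo $D_I$, the polynomial $R$ has $t_I$ as a simple root. Hence there are two valuations $\nu_\pm$ of $k$ above $D_I$, with
\begin{equation}\label{nupm}
\nu_\pm(t_I-t_\pm)=1,\qquad\nu_\pm(t_I-t_\mp)=0.
\end{equation}

From now on we fix a specialization as in \S\ref{special}. We take $G$ to be generated by $-1$, the constants in $\delta_0$, and the elements $\sigma_1$, $u_i\pm u_j$, $t_b$ and $t_b-t_{b'}$.

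\subsection{The torsor and its covering}
Let $X=\Pic^1_{C/U}$ and $\theta=\theta_{E_7}$. Let $c\in H^1(U,V)$ be the class of the $V$-torsor $\{L\in X:2L=\theta\}$. Then $X$ is the torsor associated with $c$.

The curve $E$ maps isomorphically onto the bitangent belonging to $\theta$. The contact points $P_\pm$ are the images of the points of $E\cap E_7$, which are given by $\omega=\pm s$, where $s^2=t$. In particular $X_{t_0}(\QQ)\ne\emptyset$ when $t_0$ is a large perfect square.

At $t_b$, the quartic has exactly one node, so its normalization has genus two. The $2$-torsion of the Jacobian of the normalization is a subquotient of $V$, and hence is constant. All six Weierstrass points are therefore rational, and at least four of them map to smooth points of the quartic. By Hensel's lemma $X(F_b)\neq\emptyset$.

This verifies condition (b) of Theorem \ref{second}. As in the proof of Lemma \ref{local}, it also shows that $X_t(\QQ_p)\neq\emptyset$ for large $p$ when $\ord_p(t-t_b)=1$. By Corollary \ref{test}, $c\in\fS$.

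\begin{lemma}\label{cover}
There is a $2$-covering $Y\to X$ such that, on the preimage of $U$ in the $s$-line,
$$\gamma(P_+)=\Xi(s):=\sum_{i=1}^6\alpha_i\otimes(s-u_i).$$
Moreover $e_i(c)=1$ and $e_I(c)=0$ for all $i$ and $I$.
\end{lemma}

\begin{proof}
Let $l_1,\dots,l_6$ and $l_{12}$ be equations over $U$ for the bitangents belonging to $E_1,\dots,E_6$ and $H-E_1-E_2$. On $C$, the six functions $l_i/l_{i+1}$ ($i\le5$) and $l_{12}/l_3$ have divisors divisible by $2$. Their halves represent the basis $\alpha_i+\alpha_{i+1}$, $\alpha_{123}$ of $V$.

The square roots of these functions define a $V$-torsor over $C$ which geometrically is the pull-back of multiplication by $2$; compare \cite[\S4]{BL}. The embedding $C\to X$ induces isomorphisms on $H^0$ and $H^1$ of geometric fibers. By the Leray spectral sequence, the torsor extends to a $2$-covering of $X$. The pairings of $\gamma(P_+)$ with our basis are the values of the six functions at $P_+$.

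We compute these values on $E$. The curve $E_i$ meets $E$ at $\omega=u_i$. The line $P_1P_2$ meets it at the zero of $(u_1+u_2)\omega+u_1u_2+t$. Up to factors in $\QQ(t)^\times$, the values are therefore
$$\frac{s-u_i}{s-u_{i+1}},\qquad\frac{(s+u_1)(s+u_2)}{s-u_3}.$$
Since $(s+u_i)(s-u_i)\in\QQ(t)$, it follows from \eqref{basis} that $\gamma(P_+)-\Xi$ comes from $V\otimes\QQ(t)^\times$.

This difference is unramified over $U\smallsetminus\{0\}$. As $t=s^2$, we may take it to be unramified at $0$ as well, so that it comes from $H^1(U,V)$. Twisting the covering by it gives the first assertion.

Over $\QQ(s)$ we have $\theta=P_++P_-$, so
$$c=\delta(P_--P_+)=\Xi(s)+\Xi(-s)=\sum_i\alpha_i\otimes(u_i^2-t).$$
The $s$-line is unramified over the points $t_b$, which gives the second assertion.
\end{proof}

\subsection{Verification of the remaining conditions}

\begin{lemma}\label{linear}
Let $\xi\in\bigcap_b\cN_b$ and $\kappa\in\{0,1\}$. Suppose that, modulo squares,
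$$r_i(\xi)=(-\Pi_i)^\kappa,\qquad r_I(\xi)\in\{\Pi_I^\kappa,\ t_I\Pi_I^\kappa\}$$
for all $i$ and $I$. Then $\kappa=0$ and $\xi\in\delta(V)+\FF_2c$.
\end{lemma}

\begin{proof}
Write $\xi=\xi_0+\sum_be_b\,\alpha_b\otimes(t-t_b)$. Fix $j\neq l$, let $\nu$ be a valuation of $k$ above $u_j-u_l$, and put $\beta=\alpha_j+\alpha_l$. Let $b$ be one of the indices $i$ or $I$, and let $b'$ be its image under the transposition $(j\,l)$.

If $b'=b$, then $\la\beta,\alpha_b\ra=0$. Otherwise $\la\beta,\alpha_b\ra=1$ and $\alpha_{b'}=\alpha_b+\beta$. By \eqref{table}, every difference of bad points entering $r_b(\xi)$ is a $\nu$-unit, except that $\nu(t_b-t_{b'})=1$ when $b'\ne b$.

By \eqref{delta}, the constant part of $\delta(v)$ has valuation $\la v,\beta\ra\beta$. So for $b'\ne b$ we find
\begin{align*}
0=\nu(r_b(\xi))&=\la\nu(\xi_0),\alpha_b\ra+e_b\la v_b,\beta\ra+e_{b'}+e_b\la v_b,\alpha_{b'}\ra\\
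&=\la\nu(\xi_0),\alpha_b\ra+e_b+e_{b'}.
\end{align*}
The relation $\la\nu(\xi_0),\alpha_b\ra=e_b+e_{b'}$ also holds when $b'=b$. By \eqref{basis}, the quantity $e_I+\sum_{i\notin I}e_i$ is therefore invariant under transpositions. Hence it is a constant $\varepsilon(\xi)$, independent of $I$.

On $\delta(V)$ we have $\varepsilon=0$, and $(e_1,\dots,e_6)$ takes all values. By Lemma \ref{cover}, $\varepsilon(c)=1$. Adding an element of $\delta(V)+\FF_2c\subset\fS$ does not change any $r_b(\xi)$, so we may assume that all $e_i$ and $e_I$ vanish. Then
$$\xi=\xi_0+\alpha_0\otimes h(t),\qquad h=(t-t_+)^{e_+}(t-t_-)^{e_-},$$
and $r_b(\xi)=\la\xi_0,\alpha_b\ra h(t_b)$ for $b=i$ or $I$.

Multiply these equations for $b=123,4,5,6$. Since $\alpha_{123}=\alpha_4+\alpha_5+\alpha_6$, the constant part drops out. Up to squares and a power of $t_{123}$, we obtain
$$h(t_{123})h(t_4)h(t_5)h(t_6)=\Big(-\Pi_{123}\prod_{i\le3<j}(u_i+u_j)\Big)^{\kappa}.$$
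The valuations \eqref{nupm} above $D_{123}$ give $e_+=e_-=0$. A valuation above $u_1+u_2$ then gives $\kappa=0$. Finally $\la\xi_0,\alpha_i\ra=r_i(\xi)=1$ for all $i$, so $\xi_0=0$.
\end{proof}

\subsection{Proof of Theorem \ref{main} for $r=0$}
Lemma \ref{linear} with $\kappa=0$ gives condition (a) of Theorem \ref{second}. It remains to check (c).

Suppose that $\xi\in\gamma_b+\cL_b$ for every $b$. Fix $b$, let $p$ be a large prime modulo which $t_b$ is a square, and take $t\in\QQ$ with $\ord_p(t-t_b)=1$. Choose $s\in\Z_p$ with $s^2=t$, taking $s\equiv-u_i$ when $b=i$. Then $P_+\in C_t(\QQ_p)$, and all $s-u_j$ are units. By Lemma \ref{local}, Corollary \ref{test} and Lemma \ref{cover},
$$\xi(t)+\Xi(s)\in L_p(t).$$
Hence $\xi\in\cN_b$, and $r_b(\xi)\la\Xi(s),\alpha_b\ra$ is a square modulo $p$.

For $b=i$ we have $\la\Xi(s),\alpha_i\ra\equiv-\Pi_i$. All large $p$ are available, so $r_i(\xi)=-\Pi_i$.

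For $b=I$ we have $\la\Xi(s),\alpha_I\ra\equiv\Pi_I$, by \eqref{cubic}. So $r_I(\xi)\Pi_I$ is a square modulo almost all primes modulo which $t_I$ is a square. It therefore equals $1$ or $t_I$ up to squares.

Thus $\xi$ satisfies the hypotheses of Lemma \ref{linear} with $\kappa=1$, which is impossible. This proves (c).

By Theorem \ref{second} and \S\ref{special}, infinitely many fibers of the pencil have all the properties required in Theorem \ref{main}. The specializations allowed in \S\ref{choice} are Zariski dense, and the family dominates $\mathcal M_3$. These fibers are therefore Zariski dense in $\mathcal M_3$.\qed

\end{document}
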